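\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{thmapp}{Theorem}[section]
\newtheorem{lemapp}[thmapp]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{rmk}[subsubsection]{Remark}
\numberwithin{equation}{subsection}
\makeatletter\let\c@equation\c@subsubsection\makeatother

\newcommand{\Q}{\mathbf{Q}}\newcommand{\Z}{\mathbf{Z}}\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}\newcommand{\BB}{\mathbf{B}}\newcommand{\bt}{\mathbf{t}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\GSp}{\mathrm{GSp}}\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Ad}{\mathrm{Ad}}\newcommand{\Hess}{\mathrm{Hess}}\newcommand{\reg}{\mathrm{reg}}
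\newcommand{\dR}{\mathrm{dR}}\newcommand{\simc}{\mathrm{sim}}
\newcommand{\rhobar}{\overline{\rho}}\newcommand{\rbar}{\overline{r}}
\newcommand{\cB}{\mathcal{B}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}\newcommand{\cN}{\mathcal{N}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cW}{\mathcal{W}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\al}{\alpha}\newcommand{\be}{\beta}\newcommand{\del}{\delta}
\newcommand{\lam}{\lambda}\newcommand{\sig}{\sigma}\newcommand{\nba}{\nabla}
\newcommand{\RG}[1]{\langle#1\rangle}\newcommand{\ctimes}{\widehat{\otimes}}

\title{Serre weights and Breuil--M\'ezard cycles for $\GSp_4$ without genericity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\ge 11$ and let $K/\Q_p$ be unramified with residue field $k$. We compute the Breuil--M\'ezard cycle of every regular Serre weight of $\GSp_4(k)$ and find all semisimple points on it, with no genericity hypothesis. Under Taylor--Wiles conditions, we deduce the weight part of Serre's conjecture for regular paritious weights, for $\GSp_4$-valued Galois representations with arbitrary, possibly wild, ramification above $p$. For semisimple representations the answer is the strong linkage recipe with an explicit family of exceptions. In particular, a semisimple representation can have a crystalline lift in a restricted weight that is not one of its Serre weights, contrary to a conjecture of Bhatt--Gee--Kisin.
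\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background}
The weight part of Serre's conjecture asks for a local description of the set $W(\rbar)$ of Serre weights in which an automorphic mod $p$ Galois representation $\rbar$ occurs. For $\GL_2$ such a description is known with no condition on $\rbar$ above $p$ \cite{GK,GLS}. In higher rank, explicit results have required $\rbar$ to be generic above $p$, and usually also tame.

For $\GSp_4$ the conjecture in the tame generic case is due to Herzig--Tilouine \cite{HT} and Gee--Herzig--Savitt \cite{GHS}. Lee \cite{Lee} constructed the Emerton--Gee stack of $\GSp_4$ and proved the conjecture under an inexplicit genericity condition. Le--Le Hung--Lee \cite{LLHL} proved it for tame $9$-generic representations. Beyond the generic range, Bhatt--Gee--Kisin \cite{BGK} conjecture that for a semisimple local parameter $\rhobar$ of an unramified group,
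\begin{equation}\label{eq:BGK}
W(\rhobar)=W^{\mathrm{cris}}(\rhobar)=W^{\mathrm{explicit}}(\rhobar).
\end{equation}
Here $W^{\mathrm{cris}}$ is defined by the existence of crystalline lifts, and $W^{\mathrm{explicit}}$ by strong linkage. The first equality goes back to \cite{GHS}, and \cite{BGK} proves $W^{\mathrm{cris}}\subset W^{\mathrm{explicit}}$. For $\GL_3$, Bartlett--Le Hung--Levin \cite{BLL} have proved that $W(\rbar)$ is governed by Breuil--M\'ezard cycles, and have announced a formula for these cycles.

This article removes the genericity and tameness hypotheses for the regular Serre weights of $\GSp_4$. The answer is not the one predicted by \eqref{eq:BGK}.

\subsection{Breuil--M\'ezard cycles for $\GSp_4$}
Let $K/\Q_p$ be unramified of degree $f$, with residue field $k$, and let $\cX$ be the Emerton--Gee stack of $\GSp_4$ over $K$. We index regular Serre weights $\sig(\mu)$ by Hodge types $\mu=(\mu_j)_{j\in\Z/f}$ on which the simple roots take values in $[1,p-1]$. Let $V(\mu)$ be the corresponding algebraic representation, $\cX^\mu$ the crystalline substack of Hodge type $\mu$, and $\cC_\mu$ the component of $\cX_{\mathrm{red}}$ labelled by $\sig(\mu)$. Number the four restricted alcoves $0,1,2,3$ from the bottom. Put
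\[
\cZ_{\sig(\mu)}=\sum_{\mu'}\cC_{\mu'},
\]
where $\mu'$ is obtained from $\mu$ by choosing any set of indices $j$ with $\mu_j$ in the interior of alcove $2$ and replacing these $\mu_j$ by the linked cocharacters in alcove $0$.

\begin{thm}[Theorem \ref{thm:BM}]\label{thmx:BM}
Suppose that $p\ge11$. For every $\mu$ as above,
\[
Z(\cX^\mu_{\F})=\sum_\sig[\overline{V(\mu)}:\sig]\,\cZ_\sig .
\]
These identities determine the cycles $\cZ_\sig$ uniquely.
\end{thm}

For generic weights these cycles were known from the work of Feng--Le Hung \cite{FLH} and the computations reported in \cite[\S1.4]{LLHL}.

\subsection{Semisimple points}
Let $\be$ and $\theta$ be the simple and the highest long root of the dual group. We write $\tau(w,\lam)$ for the tame inertial type of \S\ref{sub:pres}. Let $\lam\uparrow\mu$ be dominant. We call $(w,\lam)$ \emph{exceptional for $\mu$} if there is an index $j$ such that
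\begin{enumerate}
\item $\mu_j$ lies in the interior of alcove $3$, and $\lam_j$ lies in alcove $0$ or $1$;
\item $\theta(w_j\lam_{j-1})\equiv-1\pmod p$;
\item neither $\be(\mu_{j-1})$ nor $\theta(\mu_{j-1})$ is congruent to $-1$ modulo $p$.
\end{enumerate}

\begin{thm}[Theorem \ref{thm:tame}]\label{thmx:tame}
Suppose that $p\ge 11$, and let $\rhobar:G_K\to\GSp_4(\overline{\F}_p)$ be semisimple. The following are equivalent.
\begin{enumerate}
\item $\rhobar$ lies on $\cZ_{\sig(\mu)}$.
\item $\rhobar$ lies on $\cC_\mu$.
\item $\rhobar|_{I_K}\simeq\tau(w,\lam)$ for some $w$ and some dominant $\lam\uparrow\mu$ such that $(w,\lam)$ is not exceptional for $\mu$.
\end{enumerate}
\end{thm}

Deleting the last condition in (3) gives the definition of $W^{\mathrm{explicit}}$.

\subsection{Applications}
Let $F$ be a totally real field of even degree in which $p$ is unramified. We use the global setting of \cite{Lee}, recalled in \S\ref{sec:global}. A weight $\otimes_{v|p}\sig(\mu_v)$ is \emph{paritious} if the parity of $\be(\mu_{v,j})$ is independent of $v$ and $j$.

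\begin{thm}[Theorem \ref{thm:SWC}]\label{thmx:SWC}
Suppose that $p\ge11$ and that $\rbar:G_F\to\GSp_4(\overline\F_p)$ satisfies the automorphy and Taylor--Wiles hypotheses of \S\ref{sub:hyp}. A regular paritious Serre weight $\otimes_{v|p}\sig_v$ belongs to $W(\rbar)$ if and only if $\rbar|_{G_{F_v}}$ lies on $\cZ_{\sig_v}$ for every $v|p$.
\end{thm}

If $p$ splits completely and $\rbar$ arises in level prime to $p$, then every weight with the correct central character is paritious. In that case the theorem determines all regular weights in $W(\rbar)$.

\begin{cor}[Corollary \ref{cor:counter}]
For $p\ge29$ there is a semisimple $\rhobar:G_{\Q_p}\to\GSp_4(\overline\F_p)$ with $W(\rhobar)\ne W^{\mathrm{cris}}(\rhobar)$.
\end{cor}

\begin{rmk}
We do not treat irregular Serre weights. Theorems \ref{thmx:BM} and \ref{thmx:tame} have no parity condition, and their proofs are local. In Theorem \ref{thmx:SWC}, parity is needed to realize $V(\mu)$ as the weight of an algebraic automorphic form. That theorem depends on Arthur's classification in the same way as the global results of \cite{Lee}.
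\end{rmk}

\subsection{The method}
A Wach module over $K$ is a cycle of $f$ modifications of lattices with $\Gamma$-action. We study one modification at a time and regard the $\Gamma$-action on its source as a free parameter. This gives a local model in the spirit of \cite{LLHLM}. As the parameter is free, the special fiber can be computed at a generic parameter even when the Galois representation is not generic. We do this by equivariant localization, an idea used in \cite{Bar,FLH}.

The cycle of modifications is then closed by an intersection, which we show to be proper. Outside the generic range it has extra components. All of them are contracted by the map to $\cX$, and this proves Theorem \ref{thmx:BM}. The exceptional pairs are the torus-fixed points that lie only on contracted components. Torus-fixed points in the generic case were studied in \cite{BA} and \cite[Appendix A]{Lee}. For the passage from arbitrary lattices to fixed points we adapt an idea of Chen--Nie \cite{CN}, also used in \cite{BGK}.

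The global argument needs potential diagonalizability in weights up to $3(p-1)$. We prove it in Appendix \ref{app} for all regular weights, by combining Kisin's connectedness method \cite{Kis09} with Colmez's theorem that $\overline\Q_p$ is dense in $B_\dR^+$.

\subsubsection*{Organization of the paper}
Section \ref{sec:weights} contains the combinatorics. The local models are studied in \S\ref{sec:models}, and the stacks of Wach modules in \S\ref{sec:stacks}. Patched modules are discussed in \S\ref{sec:global}, and the applications are in \S\ref{sec:app}.

\subsection{Notation}
Throughout, $p\ge11$. We let $E/\Q_p$ be a sufficiently large finite extension, with integers $\cO$ and uniformizer $\varpi$. Special fibers are taken over $\F=\overline\F_p$. We fix $\sig_0:K\to E$ and put $\sig_j=\sig_0\circ\varphi^{-j}$ for $j\in\cJ=\Z/f$. The cyclotomic character has Hodge--Tate weight $1$, and $\omega$ is its reduction.

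Let $G=\GSp_4$, with standard basis $e_1,\dots,e_4$ and $\RG{e_1,e_4}=\RG{e_2,e_3}=1$. Let $T\subset B$ be the diagonal and upper triangular subgroups, and $W$ the Weyl group. The positive roots are
\[
\al=\epsilon_1-\epsilon_2,\qquad\be=\epsilon_2-\epsilon_3,\qquad\del=\al+\be,\qquad\theta=2\al+\be .
\]
For a root $\xi$ we write $E_\xi$ for a root vector and $x_\xi(z)=1+zE_\xi$. A \emph{flag} is a line $\ell$ inside a Lagrangian plane $P$.

\section{Types and weights}\label{sec:weights}

\subsection{Alcoves}\label{sub:alcoves}
A dominant $\lam\in X_*(T)$ is \emph{singular} if $p\mid\xi(\lam)$ for some root $\xi$, and \emph{degenerate} if $\al(\lam)\be(\lam)=0$. Its \emph{level} is $\lceil\theta(\lam)/p\rceil+\lceil\del(\lam)/p\rceil-2$. Let $X_\reg$ be the set of $\mu$ with $1\le\al(\mu),\be(\mu)\le p-1$. Such a $\mu$ has level $i\in\{0,1,2,3\}$, and it lies in the interior of alcove $i$ if it is nonsingular.

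Let $s_1,s_2,s_3$ be the reflections in the hyperplanes $\theta=p$, $\del=p$, $\theta=2p$. Put $\mu^{(i)}=\mu$ and $\mu^{(m-1)}=s_m\mu^{(m)}$. The dominant $\lam\uparrow\mu$ are $\mu^{(0)},\dots,\mu^{(i)}$, and $\mu^{(m)}$ has level $m$. There are three kinds of singular $\mu\in X_\reg$:
\begin{itemize}
\item $\theta(\mu)=p$, of level $0$;
\item $\del(\mu)=p$, of level $1$, with $\al(\mu^{(0)})=0$ and $\be(\mu^{(0)})=\be(\mu)$;
\item $\theta(\mu)=2p$, of level $2$, with $\be(\mu^{(1)})=\be(\mu^{(0)})=0$.
\end{itemize}
In the coordinates $(\theta/2,\be/2)$, the $p$-dilated affine Weyl group $W_p$ acts by signed permutations and by translations in $p\Z^2$. It follows that for singular $\mu$ the $\mu^{(m)}$ are the only dominant $\lam\le\mu$ in $W_p\mu$.

\subsection{Serre weights}\label{sub:SW}
For $\mu\in X_\reg^\cJ$, let $V(\mu)$ and $\sig(\mu)$ be the Weyl module and the Serre weight of highest weight $\mu-\eta$, using the self-duality of $\GSp_4$ and the element $\eta$ of \cite[\S2.1]{Lee}. The $\sig(\mu)$ are exactly the regular Serre weights. By \cite{Jan}, the reduction of $V(\mu)$ is multiplicity free. Its constituents are the $\sig(\mu')$ such that, for each $j$, either $\mu'_j=\mu_j$, or $\mu_j$ is nonsingular of level $i\ge1$ and $\mu'_j=\mu_j^{(i-1)}$.

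We use the following from \cite[\S4.1]{Lee}. The stacks $\cX_{\mathrm{red}}$ and $\cX^\mu_\F$ have pure dimension $4f$. A general point of $\cC_\mu$ has a unique stable flag, and inertia acts on its graded pieces by $\prod_j\mu_j(\omega_{K,\sig_j})$. These characters determine the component, except for the choice between a peu and a tr\`es ramifi\'ee extension at a simple root. On $\cC_\mu$ the unramified parts of the characters vary freely.

\subsection{Tame inertial types}\label{sub:pres}
For $w\in W^\cJ$ and $\lam\in X_*(T)^\cJ$ put
\[
\tau(w,\lam)=\prod_{i=0}^{4f-1}(w_0w_{-1}\cdots w_{1-i}\lam_{-i})\bigl(\omega_{4f}^{p^i}\bigr):I_K\to T(\F).
\]
Here subscripts lie in $\cJ$, and $\omega_{4f}$ is the fundamental character of an embedding extending $\sig_0$.

\begin{defn}\label{def:res}
Let $\mu\in X_\reg^\cJ$. An index $j$ is \emph{resonant} if $\mu_j$ has level $3$ and one of $\be(\mu_{j-1})$, $\theta(\mu_{j-1})$ is $1$ modulo $p$. It is \emph{doubly resonant} if the other one is $-1$ modulo $p$, and \emph{simply resonant} otherwise.
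\end{defn}

In the doubly resonant case $(\al,\be)(\mu_{j-1})$ is $(1,p-1)$ or $(p-1,1)$. A pair $(w,\lam)$ with $\lam\uparrow\mu$ is exceptional if and only if, for some simply resonant $j$, the level of $\lam_j$ is at most $1$ and $\theta(w_j\lam_{j-1})\equiv-1$.

\section{Local models for Wach modules}\label{sec:models}

\subsection{Definition}
Choose a coordinate $Y$ on $\widehat{\mathbf G}_m$ with $[p](Y)=pY+Y^p$. Put $t=-Y^{p-1}$ and $q=t-p$. Then $\Z_p[[t]]$ is the ring of $\F_p^\times$-invariants, and $\varphi(t)=tq^{p-1}$. Let $\gamma=[1+p]$. The formal group law begins with $X+Y-((X+Y)^p-X^p-Y^p)/(p-p^p)$. Hence $\gamma(Y)/Y\equiv1-t-t^2$ modulo $(p,t^3)$, and modulo $p$ we get
\begin{equation}\label{eq:gamma}
\gamma(t)=t+t^2+O(t^3),\qquad\gamma(t^{-1})-t^{-1}=-1-t+O(t^2).
\end{equation}

For a $\Z_p$-algebra $R$, let $S_R$ be the $tq$-adic completion of $R\otimes\Z_p[[t]]$. Put $LG(R)=G(S_R[1/q])$ and $L^+G(R)=G(S_R)$, and let $L^nG$ be the kernel of reduction modulo $t^n$. We set
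\[
\Gr=L^+G\backslash LG,\qquad H=L^+G/L^4G,\qquad\cB=L^1G/L^4G .
\]
Over a field, $F\in LG$ has \emph{type} $\lam$ if $\lam$ is dominant and $F\in L^+G\,q^\lam L^+G$. We only consider $F$ for which $\Ad(F)^{\pm1}$ has a pole of order at most $3(p-1)$. For $g\in L^1G$ consider the closed condition
\begin{equation}\label{eq:W}
F\varphi(g)\gamma(F)^{-1}\in L^1G .
\end{equation}
We call $g$ the \emph{input} and the left side the \emph{output}. Since $\varphi(t^4)=t^4q^{4(p-1)}$, the condition depends only on the image of $(g,F)$ in $\cB\times\Gr$. The image of the output in $\cB$ depends only on $g\in\cB$ and $F\in L^4G\backslash LG$.

After inverting $p$, \eqref{eq:W} says that a lattice at $q=0$ is stable under $\varphi(g)\gamma$. This operator is trivial modulo $q$, and $\gamma$ acts on $(q)/(q^2)$ by $1+p$. So the operator has a unique invariant trivialization at $q=0$ lifting the given one modulo $q$. For $\mu\in X_\reg$, the solutions of type $\mu$ therefore form a $G/B$-bundle over $\cB_E$.

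\begin{defn}
The \emph{local model} $M(\mu)$ is the closure of this bundle in $\cB\times\Gr$. We let $S^\circ(\lam)\subset(\cB\times\Gr)_\F$ be the reduced locus of solutions of type $\lam$, and $S(\lam)$ its closure.
\end{defn}

\subsection{Strata in characteristic $p$}
For $g\in\cB_\F$, the operator $g\gamma$ is unipotent modulo $t^4$. Its logarithm is $\log(\gamma)(t)/t$ times a connection
\[
\nba=t\tfrac{d}{dt}+A+tA'+t^2A''\pmod{t^3},\qquad g\equiv1+tA\pmod{t^2}.
\]
This identifies $\cB_\F$ with the space of such connections, compatibly with gauge transformations by $H$. Scalar parts play no role below, and we use $A$ also for the projection of the residue to $\mathfrak{sp}_4$. Put $\kappa(v)=\RG{v,A'v}$. The restriction of $\kappa$ to $\ker(1-2A)$ is gauge invariant.

Write a point of type $\lam$ as $F=t^\lam h_0$ with $h_0\in L^+G$. Since $h_0\varphi(g)\gamma(h_0)^{-1}\equiv1$ modulo $t^2$, the output has lower triangular residue with diagonal $-\lam$. The \emph{Hodge flag} $\ell\subset P$ is the reduction of $h_0^{-1}(\F e_1\subset\F e_1+\F e_2)$. On the output side, the \emph{conjugate flag} is $\F e_4\subset\Pi=\F e_3+\F e_4$. For degenerate $\lam$, only the corresponding partial flags are intrinsic.

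For a root $\xi$ with $\xi(\lam)>0$, put $d_\xi=\lceil\xi(\lam)/p\rceil-1$ and $k_\xi=p(d_\xi+1)-\xi(\lam)\in[0,p-1]$.

\begin{lemma}\label{lem:strata}
Suppose that $\lam$ is nonsingular with $\theta(\lam)\le3(p-1)$, or that $\lam\uparrow\mu$ for some $\mu\in X_\reg$.
\begin{enumerate}
\item The points of $S^\circ(\lam)$ over $\nba$ are the $F=t^\lam u\varphi(h)$ with $h\in G(\F[[t]])$ such that, whenever $\xi(\lam)>0$, the $(-\xi)$-component of $h\nba h^{-1}$ has the form $c_\xi t^{d_\xi}+O(t^{d_\xi+1})$. Here $h$ is taken modulo the elements $h'$ with $t^\lam\varphi(h')t^{-\lam}\in L^+G$. The lower unipotent factor $u$ is a polynomial function of $(\nba,h)$, and it is trivial if $c_\xi=0$ whenever $k_\xi=0$.
\item Put $N_m=\sum_{k_\xi=m}c_\xi E_{-\xi}$. Modulo $t^2$ the output connection is lower triangular. Its residue is conjugate to $-\lam-N_0$. If $[N_0,N_1]=0$, a lower triangular gauge transformation takes it to $t\frac d{dt}-\lam-N_0-tN_1$ modulo $t^2$.
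\end{enumerate}
In particular, $S^\circ(\lam)$ is irreducible of dimension $\dim\cB_\F+\#\{\xi:\xi(\lam)>0\}$.
\end{lemma}

\begin{proof}
We can write $F=t^\lam u\varphi(h)$ with $h$ constant and $u\equiv1$ lower unipotent. Put $\widehat g=hg\gamma(h)^{-1}$. Then \eqref{eq:W} says that the $(-\xi)$-entries of $u\varphi(\widehat g)\gamma(u)^{-1}$ vanish modulo $t^{\xi(\lam)+1}$. Note that $\varphi(\widehat g)$ is a series in $t^p$ with constant term $1$.

Suppose that $u=1+t^nZ+\cdots$. The component $Z_{-\xi}$ can be removed if $n\ge\xi(\lam)$, and can be absorbed in $h$ if $p\mid n$. Otherwise the coefficient of $t^{n+1}$ forces $Z_{-\xi}=0$, unless $p\mid n+1$. If $p\mid n+1$ and $n+1<\xi(\lam)$, the coefficient of $t^{n+2}$ forces $Z_{-\xi}=0$, by the term $-t$ in \eqref{eq:gamma}. So the first term that can survive has $n+1=\xi(\lam)\equiv0$, and it is determined by the coefficient of $t^{\xi(\lam)}$ in $\varphi(\widehat g)$.

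If $\xi=\theta$, no further condition remains. If $\xi=\del$, then $\del(\lam)=p$. The surviving term affects the $(-\theta)$-entry only in degrees at least $2p-1\ge\theta(\lam)$, and when $\theta(\lam)=2p-1$ this is compensated by a unique term of degree $2p-2$ in $u$. The remaining conditions say that the $(-\xi)$-entries of $\widehat g$ vanish modulo $t^{d_\xi+1}$. They define a $\gamma$-stable subgroup, and taking logarithms gives (1).

For (2), modulo $t^3$ the output is the product of $(t/\gamma(t))^\lam$ and the contributions of the terms $c_\xi t^{p(d_\xi+1)}$ of $\varphi(\widehat g)$ with $k_\xi\le2$. By \eqref{eq:gamma}, the transformation $x_{-\xi}(-c_\xi t^{p(d_\xi+1)-1})$ multiplies such a term by $-t$, to leading order. For $k_\xi=0$ this transformation is the leading term of $u$. For $k_\xi>0$ it is an integral gauge transformation of the output. Apart from $[N_0,N_1]$, the commutators that arise lie in root spaces with $\xi(\lam)\not\equiv0,-1$, and can be gauged away modulo $t^2$.

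Finally, $h$ ranges over an irreducible variety of dimension $\sum(d_\xi+1)$, and imposes $\sum d_\xi$ independent affine linear conditions on $\nba$.
\end{proof}

Let $\lam\uparrow\mu$. In a basis adapted to the Hodge flag we can take $h^{-1}=x_{-\theta}(at+ct^2)x_{-\del}(bt)$. The coordinates $a,b,c$ occur from levels $1,2,3$ on, respectively. There is no condition in level $0$. The conditions in levels $1$, $2$, $3$ are, respectively,
\begin{equation}\label{eq:cond}
\RG{\ell,A\ell}=0;\qquad A\ell\subset P;\qquad A\ell\subset P\ \text{ and }\ Q:=(1-2A_{11})a-2A_{21}b+\kappa(e_1)=0 .
\end{equation}
Indeed, $Q$ is the coefficient of $t$ in $\RG{v,\nba v}$ for $v=h^{-1}e_1$. We have $c_\al=A_{21}$ and $c_\be=A_{32}$. We also have $c_\del=A_{31}$ in levels $0$ and $1$, $c_\theta=A_{41}$ in level $0$, and $c_\theta=Q$ in level $2$. We write $\Hess(A)$ for the variety of flags with $A\ell\subset P$.

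\subsection{Torus-fixed points and the special fiber}\label{sub:BS}
Let $\mu\in X_\reg$ have level $i$. For $w\in W$ and $m\le i$, denote the point $t^{\mu^{(m)}}w$ of $\Gr_\F$ by $[w,m]$. Its Hodge line is $w^{-1}e_1$.

Suppose first that $\mu$ is nonsingular. The map $h\mapsto t^\mu\varphi(h)$ embeds an affine flag variety in $\Gr_\F$, and the closure of our orbit has a Bott--Samelson resolution $\Sigma_i\to G/B$. The fiber of $\Sigma_1$ is the projective line with coordinate $a$. The fiber of $\Sigma_2$ is the blow-up of the projective plane with affine coordinates $(a,b)$ at the point $(a:b:1)=(0:1:0)$. Finally $\Sigma_3\to\Sigma_2$ is a $\PP^1$-bundle with coordinate $c$.

Let $\widetilde S_i\subset\cB_\F\times\Sigma_i$ be defined by \eqref{eq:cond}, with $Q$ viewed as a linear form on the projective plane. Over each point of $\Sigma_i$ these are independent affine linear conditions on $\nba$. So $\widetilde S_i$ is smooth and irreducible, and it maps birationally onto $S(\mu)$.

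Over the standard flag, $\Sigma_2$ has the following $T$-fixed points:
\[
\begin{array}{c|c|c|c}
&\text{position}&\text{image}&\text{weights along the fiber}\\\hline
z_2&a=b=0&[1,2]&\theta,\ \del\\
z_1&a=0,\ b=\infty&[1,1]&\theta,\ -\del\\
z_0&a=\infty,\ b/a=\infty&[1,0]&-\theta,\ \al\\
z_0'&a=\infty,\ b/a=0&[s_\al,0]&-\theta,\ -\al
\end{array}
\]
The points $z_1,z_0$ lie on the exceptional curve. The fiber of $\Sigma_3$ over $z_2$ joins $[1,2]$ to $[1,3]$. Over each of the other three points it joins the image $[w,m]$ to $[s_\be w,m]$.

\begin{lemma}\label{lem:fixed}
For every $\mu\in X_\reg$ and every diagonal $\nba$, all the points $[w,m]$ lie in the fiber $S(\mu)_\nba$.
\end{lemma}

\begin{proof}
For nonsingular $\mu$ this follows from \eqref{eq:cond}, since $Q=(1-2A_{11})a$ over a $T$-fixed flag. For singular $\mu$, keep the flag fixed and let first $b$ (if present) and then $a$ tend to infinity. The factor $u$ is trivial in level $1$. In level $2$ it is $x_{-\theta}(-Qt^{2p-1})$, which is independent of $b$ and fixes the first limit.
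\end{proof}

\begin{prop}\label{prop:cycle}
Write $S_m$ for $S(\mu^{(m)})$. If $\mu$ is singular, then $[M(\mu)_\F]=[S(\mu)]$. If $\mu$ is nonsingular of level $0,1,2,3$, then $[M(\mu)_\F]$ is, respectively,
\[
[S_0],\qquad[S_1]+[S_0],\qquad[S_2]+[S_1]+[S_0],\qquad[S_3]+[S_2]+[S_0].
\]
Every point of $M(\mu)_\F$ has type $\lam\uparrow\mu$.
\end{prop}

\begin{proof}
On the generic fiber, the output has eigenvalues $(1+p)^{-\mu}$ at $q=0$. So on $M(\mu)_\F$ its residue has the characteristic polynomial of $-\mu$. The type $\lam$ of a point of $M(\mu)_\F$ thus satisfies $\lam\le\mu$ and $\lam\in W\mu+pX_*(T)$. Since $\pi_1(G)$ is torsion free, $\lam\in W_p\mu$. By Lemma \ref{lem:strata}, $[M(\mu)_\F]=\sum n_\lam[S(\lam)]$, the sum being over nondegenerate such $\lam$.

The gauge transforms of diagonal connections are dense in $\cB_\F$. We may therefore choose a diagonal $\cO$-point of $\cB$ over which $M(\mu)$ and the $S(\lam)$ are flat, with generic reduction $\nba$. Over it, $M(\mu)$ is a $T$-equivariant degeneration of $G/B$. We compare equivariant multiplicities at fixed points \cite{Bri}. Put $\Delta=\al\be\del\theta$. Let $\chi_\lam$ be the function with value $\mathrm{sgn}(w)/\Delta$ at $t^\lam w$ and zero elsewhere. The degeneration has multiplicity function $\chi_\mu$. That of $S(\lam)_\nba$ is $\chi_\lam$ plus terms supported on smaller types. So the $n_\lam$ are determined by these functions, and the singular case follows.

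In the nonsingular case write $\chi_m=\chi_{\mu^{(m)}}$. The fiber of $S_0$ gives $\chi_0$, and that of $S_1$ gives $\chi_1-\chi_0$. The surface $\Hess(A)$ has weights $\al,\be$ at the standard flag. For $S_2$, the contributions to $[1,0]$ of $z_0$ and of the $s_\al$-translate of $z'_0$ are $\mp1/(\al^2\be\theta)$. They cancel, so $S_2$ gives $\chi_2-\chi_1$.

For $S_3$, the equation $Q=0$ excludes $z_0'$. It removes the weight $\theta$ at $z_2$, and one weight $\al$ at each of $z_1$ and $z_0$. The multiplicities at $[1,1]$ and $[1,0]$ are therefore
\[
-\frac1{\be^2\del\theta}+\frac1{\al\be^2\theta}=\frac1\Delta,\qquad-\frac1{\al\be^2\theta}+\frac1{\be^2\del\theta}=-\frac1\Delta .
\]
So $S_3$ gives $\chi_3-\chi_2+\chi_1-\chi_0$. Solving for $\chi_i$ yields the formulas, and the last assertion follows.
\end{proof}

\subsection{Dimensions of fibers}
In this subsection $A$ is not nilpotent. We call $\nba$ \emph{cyclic} if $A$ has a cyclic vector, and \emph{critical} if $A^2=1/4$ and $\kappa$ vanishes on $\ker(1-2A)$. A flag is \emph{transverse} if it is opposite to every $A$-stable flag.

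\begin{lemma}\label{lem:fibers}
Let $\lam\uparrow\mu$.
\begin{enumerate}
\item If $\lam$ is degenerate, then $\dim S^\circ(\lam)_\nba\le3$. In general $\dim S^\circ(\lam)_\nba\le4$, unless $\lam$ has level $3$ and $\nba$ is critical. In that case the locus $\ell\subset\ker(1-2A)$ has dimension $5$, and its complement has dimension at most $4$.
\item Let $\nba$ be cyclic and $\lam$ nondegenerate. Then $S^\circ(\lam)_\nba$ has a component of dimension $4$ whose general flag is transverse. It has another component only if $\lam$ has level $3$ and $e=\ker(1-2A)$ is a line with $\kappa(e)=0$. That component is the locus $\ell=e$.
\item Under the hypotheses of (2), $S(\lam)_\nba\setminus S^\circ(\lam)_\nba$ has dimension at most $3$. For nonsingular $\lam$ the same holds for its preimage in $\widetilde S_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equation $\RG{\ell,A\ell}=0$ defines a quadric surface whose rank is that of $A$. The map from $\Hess(A)$ to this quadric is bijective away from the eigenlines of $A$, and has fiber $\PP^1$ over each eigenline. The eigenspaces have dimension at most $2$, so $\Hess(A)$ has pure dimension $2$. The linear part of $Q$ vanishes exactly when $\ell\subset\ker(1-2A)$. This gives (1) and the description of the extra component.

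If $A$ is cyclic, it has rank at least $3$ and finitely many eigenlines. So the quadric and $\Hess(A)$ are irreducible, and a general $\ell$ on the quadric is spanned by a cyclic vector. Then $\ell\subset\ell+A\ell$ is transverse. This gives (2).

Part (3) follows from (1) for singular $\lam$, and from $\dim\Hess(A)=2$ in levels at most $2$. In level $3$, the divisor $Q=0$ in $\Sigma_2|_{\Hess(A)}$ has dimension $3$. It meets the boundary in one point over each flag with $A_{21}\neq0$. The remaining flags form a curve, so the intersection with the boundary has dimension at most $2$.
\end{proof}

\subsection{The resonant local model}\label{sub:res}
Let $\mu$ have level $3$. We now remove the extra component of Lemma \ref{lem:fibers}(2). Define $\cB'\to\cB_\F$ in one of two ways.
\begin{itemize}
\item In the \emph{simple case}, $\cB'$ consists of the $\nba$ for which $1/2$ is a simple eigenvalue of $A$ and $\kappa$ vanishes on the eigenline $e$.
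\item In the \emph{double case}, $\cB'$ consists of the pairs $(\nba,e)$ for which $1/2$ is a double eigenvalue of $A$ and $e\subset\ker(1-2A)$ is a line with $\kappa(e)=0$.
\end{itemize}
In both cases $\cB'$ is open in an affine bundle over a flag variety. So it is smooth and irreducible, and its general point is cyclic. Let $\widetilde S'$ be the closure of the locus $\ell\ne e$ in $\widetilde S_3\times_{\cB}\cB'$, and let $S'$ be its image in $\cB'\times\Gr_\F$.

Every component of $\widetilde S'$ has dimension at least $\dim\cB'+4$. The boundary has fibers of dimension at most $3$ over cyclic points and at most $4$ elsewhere, so it contains no component. Hence every component of $S'$ has dimension at least $\dim\cB'+4$.

\begin{lemma}\label{lem:res}
\begin{enumerate}
\item Over a cyclic point of $\cB'$, the locus in $S'$ where the type is $\mu$ and $\ell=e$ has dimension at most $3$.
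\item In the simple case, let $\nba$ be diagonal. Then $[w,m]$ lies in $S'_\nba$ if and only if $m\ge2$ or its Hodge line differs from $e$.
\item In the double case, let $A$ be diagonal, with $\ker(1-2A)=e\oplus e'$ for coordinate lines $e,e'$. Suppose that $A'$ is the sum of a diagonal matrix and $\nu$ times the long root vector that is nonzero on $e'$. Then $[w,m]$ lies in the fiber of $S'$ over $(\nba,e)$, provided that $\nu=0$ or its Hodge line differs from $e'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Where $\ker(1-2A)$ is a line, the coefficients of $Q$ generate the ideal of the locus $\ell=e$. Indeed the coefficients of $a$ and $b$ are the coordinates of $(1-2A)\ell$, and $\kappa(e)=0$. At a flag $e\subset P$ with $P\not\subset\mathrm{im}(1-2A)$, the family $\Hess(A)$ is smooth over $\cB'$, and $\ell=e$ is a relative divisor. Near such a flag, $\widetilde S'$ is therefore defined by the nonzero linear form obtained by dividing $Q$ by an equation of this divisor. Since $\mathrm{im}(1-2A)=\ker(1+2A)^\perp\neq e^\perp$, this applies to a general $P$. This proves (1).

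In the simple case it applies to every $P$. At a $T$-fixed flag with $\ell=e$, moving $\ell$ inside $P$ shows that the divided form is a multiple of $b$. So $z_2$ and $z'_0$ occur over such a flag, and $z_1$ and $z_0$ do not. Over a $T$-fixed flag with $\ell\ne e$, exactly $z_2,z_1,z_0$ occur. A fixed point of $S'_\nba$ has a fixed preimage, so (2) follows from the table in \S\ref{sub:BS}.

In (3), the points with Hodge line different from $e$ are obtained as in Lemma \ref{lem:fixed}. Consider a $T$-fixed flag $e\subset P$. If $P\ne e\oplus e'$, the point $z_2$ persists when $\ell$ moves inside $P$, so it lies in the closure. If $P=e\oplus e'$, add to $A$ a nilpotent $n\neq 0$ mapping $e'$ to $e$, and take $\ell=e+ye'$. Then $Q/y$ tends to a nonzero multiple of $a$ as $y\to0$. The total transform of the line $a=0$ contains $z_2,z_1,z_0$, and we let $n\to0$. The remaining fixed points are joined to these by fibers of $\Sigma_3\to\Sigma_2$.
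\end{proof}

\section{Moduli stacks of Wach modules}\label{sec:stacks}

\subsection{Charts}\label{sub:charts}
A Wach module with $G$-structure over a $p$-adically complete ring is a cycle of lattices $(M_j)_{j\in\cJ}$. Locally it is given by matrices $F_j\in LG$ and $g_j\in L^1G$ with
\[
g_j=F_j\varphi(g_{j-1})\gamma(F_j)^{-1},
\]
up to change of bases. By \cite{Ber}, over the integers of a finite extension of $E$ these are equivalent to $G$-valued crystalline representations. We use the contravariant equivalence, and number the lattices so that the type of $F_j$ in characteristic zero is the Hodge type at $\sig_j$. A \emph{monomial} Wach module over $\F$ has $F_j=t^{\lam_j}n_j$ with $n_j\in N(T)(\F)$, and $g_j$ diagonal. Its Galois representation is semisimple with inertial type $\tau(w,\lam)$, where $w_j$ is the image of $n_j$.

The maps $X\mapsto F_j\varphi(X)F_j^{-1}$ are contractions on $L^4G$. Successive approximation thus gives two facts. A solution $(g_j)$ modulo $t^4$ lifts uniquely to an exact one. Left multiplication of $(F_j)$ by an element of $(L^4G)^\cJ$ is effected by a unique change of bases in $(L^4G)^\cJ$.

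Let $\mu\in X_\reg^\cJ$, and let $\widehat M(\mu_j)\subset\cB\times(L^4G\backslash LG)$ be the $H$-torsor over $M(\mu_j)$. In $\prod_j\widehat M(\mu_j)$ impose the condition
\begin{equation}\label{eq:glue}
\text{the output of step $j-1$ equals the input of step $j$, for all $j$.}
\end{equation}
The quotient of the $p$-adic completion by $H^\cJ$ is a closed substack $\cW(\mu)$ of the stack of Wach modules. Using the $S(\lam_j)$ in place of the $M(\mu_j)$ gives a stack $\cS(\lam)$ over $\F$. As $\cB$ is smooth, \eqref{eq:glue} consists locally of $f\dim\cB_\F$ equations. So the components of $\cW(\mu)$ have dimension at least $4f+1$. For nondegenerate $\lam$, those of $\cS(\lam)$ have dimension at least $4f$.

Inverting $t$ gives $\pi:\cW(\mu)\to\cX$. It is representable and projective, because lattices of bounded height in an \'etale $\varphi$-module form a projective scheme \cite[\S3.1]{EG} and our other conditions are closed. Over the generic fiber of a framed deformation ring, $\pi$ is a proper monomorphism by the uniqueness of Wach modules. It factors through the crystalline locus of Hodge type $\mu$ and maps onto it. That locus is reduced, so $\pi$ is an isomorphism onto it.

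\subsection{Irreducible components}
For a Wach module over $\F$, write $\lam_j$ for the type of $F_j$, $\ell_j$ for its Hodge line, and $\nba_j,A_j,\Pi_j$ for the data attached to its output. We assume that $\lam\uparrow\mu$.

\begin{defn}
The module is \emph{good} if, for every $j$, the type $\lam_j$ is nondegenerate, $\nba_{j-1}$ is cyclic, and the Hodge flag of $F_j$ is transverse. It is \emph{mobile at $j$} if $\lam_j$ has level $3$, $\be(\lam_{j-1})>0$, and $\ell_j\subset\Pi_{j-1}\cap\ker(1-2A_{j-1})$.
\end{defn}

\begin{lemma}\label{lem:contract}
Through a mobile point there is a curve of Wach modules of type $\lam$ in a fiber of $\pi$. On the locus of good points of type $\lam$, the map $\pi$ is quasi-finite.
\end{lemma}

\begin{proof}
Let the point be mobile at $j$. Use the basis of $M_{j-1}$ given by $h$ in Lemma \ref{lem:strata}, and put $M(z)=x_\theta(z/t)M_{j-1}$. The $(-\theta)$-entry of $\widehat g$ vanishes modulo $t^3$. Its $(-\al)$- and $(-\del)$-entries vanish modulo $t^2$, and $\widehat g_{11}/\widehat g_{44}\equiv1+t$ modulo $t^2$. By \eqref{eq:gamma}, $x_\theta(-z/t)\,\widehat g\,x_\theta(z/\gamma(t))\in L^1G$. So we may replace $M_{j-1}$ by $M(z)$.

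This multiplies $F_j$ on the left by $x_\theta(zt^{\theta(\lam_j)-p})\in L^4G$. Next, the $M(z)$ lie on the projective line of lattices attached to $\ell_j\subset M_{j-1}/t$. This line can equally be parametrized by the elements $1+zt^{-1}X$, where $X$ is a rank one element of $\mathfrak{sp}_4$ with image $\ell_j$ that is constant in the output basis of step $j-1$. As $\ell_j\subset\Pi_{j-1}$ and $\be(\lam_{j-1})>0$, these elements preserve $t^{\lam_{j-1}}\F[[t]]^4$. So the type of $F_{j-1}$ is also unchanged for general $z$. The argument includes the case $f=1$.

Now suppose that a fiber contains a curve of good points of type $\lam$. A tangent vector at a smooth point is a tuple of polar parts $X_j\in\mathfrak g((t))/\mathfrak g[[t]]$ with
\[
\Ad(F_j)\varphi(X_{j-1})-X_j\in\mathfrak g[[t]]+\Ad(F_j)\mathfrak g[[t]].
\]
Choose $j$ such that $X_{j-1}=t^{-m}Z+\cdots$ has the largest pole order. Since $pm>m$, the relation shows that $Z$ lies in the nilradical attached to the Hodge flag of $F_j$. The condition on $\gamma$ gives $[A_{j-1},Z]=mZ$. So $Z$ also lies in the nilradical attached to some $A_{j-1}$-stable flag. Transversality forces $Z=0$, a contradiction.
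\end{proof}

\begin{prop}\label{prop:comp}
The locus of Wach modules over $\F$ with types $\lam\uparrow\mu$ has dimension at most $4f$. A general point of an irreducible subset of dimension $4f$ is good, or is mobile at some $j$ in one of the following two ways:
\begin{enumerate}
\item[(a)] all $\nba_i$ are cyclic, and step $j$ is a general point of the extra component in Lemma \ref{lem:fibers}(2);
\item[(b)] $(\al,\be)(\lam_{j-1})=(0,1)$.
\end{enumerate}
If the subset lies in $\cS(\lam')$ with $\lam'$ nondegenerate, then $\lam=\lam'$ in the good case and in case (a).
\end{prop}

\begin{proof}
\emph{Step 1.} There are finitely many gauge classes of $\nba$ whose residue has a given semisimple part $s$. Indeed, $\nba$ is equivalent to $t\frac d{dt}+s+n_0+tn_1+t^2n_2$, with $n_0$ nilpotent and $[s,n_i]=-in_i$. The values in $\{0,\pm1,\pm2\}$ taken by roots on $s$ are the values of a rational cocharacter $\tilde s$, because the linear relation among any three pairwise independent roots gives an integer of absolute value at most $8<p$. Consider the reductive subgroup whose roots are integral on $\tilde s$. We may take $n_0+n_1+n_2$ in the nilradical of a Borel subgroup of it whose roots are nonpositive on $\tilde s$. Conjugation by this Borel subgroup is realized by gauge transformations. It has finitely many orbits on its nilradical, since the root system is contained in $C_2$.

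Stratify by the types, by the classes of the $\nba_j$, and by gauge invariant constructible conditions $\Psi_j\subset S^\circ(\lam_j)_{\nba_{j-1}}$. To give a point of the chart, one chooses the $\nba_j$ in their orbits, points of the $\Psi_j$, and bases in which the outputs equal the $\nba_j$. For each $j$ the first and last choices together contribute $\dim H$. So the stratum has dimension $\sum_jD_j$, where $D_j=\dim\Psi_j$.

\emph{Step 2.} Let $\varepsilon(\nba)$ be $0$ if $\nba$ is cyclic, $1$ if it is critical, and $1/2$ otherwise. We claim that
\begin{equation}\label{eq:pot}
D_j\le4+\varepsilon(\nba_{j-1})-\varepsilon(\nba_j).
\end{equation}
If $\nba_j$ is cyclic, this is Lemma \ref{lem:fibers}(1). Otherwise, by Lemma \ref{lem:strata}(2), either $\lam_j$ is degenerate, or it is singular and $N_0=0$. The equation $N_0=0$ is $A_{41}=0$, $A_{31}=0$, or $Q=0$, in levels $0$, $1$, $2$ respectively. So $D_j\le3$, except that $D_j\le4$ in level $2$ with critical input. A critical output occurs only for
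\[
(\al,\be)(\lam_j)\in\{(0,1),(0,p-1),(1,p-1),(p-1,1)\},
\]
and these have level at most $1$. This proves \eqref{eq:pot}, with strict inequality if $\varepsilon(\nba_j)=1/2$.

Suppose that $\nba_j$ is critical and that equality holds. Then the input is cyclic and $D_j=3$. Criticality means $N_0=N_1=0$. In the second and third cases above this makes $P$ stable under $A_{j-1}$, and in the fourth it makes $\ell$ stable. Each gives $D_j\le2$. So $(\al,\be)(\lam_j)=(0,1)$.

\emph{Step 3.} Summing \eqref{eq:pot} gives the bound $4f$. On a stratum of dimension $4f$, equality holds for every $j$. If some $\nba_{j-1}$ is critical, then $\ker(1-2A_{j-1})=\Pi_{j-1}$ and $D_j=5$, so we are in case (b).

Otherwise all $\nba_j$ are cyclic and all $D_j=4$. By Lemma \ref{lem:fibers}(2), a general point is good unless some step $j$ lies on the extra component $\ell_j=e$. We must show that then $e\subset\Pi_{j-1}$. If not, $1/2$ is not an eigenvalue on $\Pi_{j-1}$. It is then a simple eigenvalue, and $\xi(\lam_{j-1})\equiv-1$ for $\xi=\be$ or $\xi=\theta$. By Lemma \ref{lem:strata}(2), $\kappa(e)=0$ forces $c_\xi=0$ at step $j-1$. For $\xi=\be$, the level is at least $2$, and this says that $P$ is stable. For $\xi=\theta$, it says $A_{41}=0$ in level $0$ or $Q=0$ in level $2$. None of these holds on a whole component of the fiber. So $D_{j-1}\le3$, a contradiction.

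The last assertion follows from Lemma \ref{lem:fibers}(3).
\end{proof}

\subsection{Cycles}
Write $[M(\mu_j)_\F]=\sum n(\mu_j,\lam_j)[S(\lam_j)]$ as in Proposition \ref{prop:cycle}, and put $n(\mu,\lam)=\prod_jn(\mu_j,\lam_j)$.

\begin{prop}\label{prop:push}
We have $Z(\cX^\mu_\F)=\sum_\lam n(\mu,\lam)\,\cC_\lam$. The stack $\cS(\mu)$ has a generically good component, and every such component maps onto $\cC_\mu$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:comp}, the intersections \eqref{eq:glue} defining $\cW(\mu)$ and the $\cS(\lam)$ are proper, and $\cW(\mu)$ has no vertical component. The intersection cycle $[\cS(\lam)]$ is effective with support $\cS(\lam)$. Horizontal components of $\cW(\mu)$ have intersection multiplicity one, by \S\ref{sub:charts} and the smoothness of the generic fiber of $M(\mu_j)$. Intersection with \eqref{eq:glue} commutes with intersection with the divisor of $\varpi$ \cite[Theorem 6.4]{Ful}. We push forward along the proper birational map $\pi$, which can be done over each framed deformation ring, and obtain
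\[
Z(\cX^\mu_\F)=\sum_\lam n(\mu,\lam)\,\pi_*[\cS(\lam)].
\]

By Lemma \ref{lem:contract}, mobile components contribute zero, and each good component maps onto a component of $\cX_{\mathrm{red}}$. At a good point each Hodge flag is opposite to the preceding conjugate flag. The slope decomposition then gives a unique $\varphi$-stable flag lifting the conjugate flags, and uniqueness makes it $\gamma$-stable. So the Galois representation is triangular with inertial characters $\prod_j\lam_j(\omega_{K,\sig_j})$. Suppose that a simple root takes the value $1$ on all $\lam_j$. The corresponding rank two subquotient is then a Wach module of height one. It lifts to characteristic zero, since \eqref{eq:W} is vacuous in height one, so it is not tr\`es ramifi\'ee. By \S\ref{sub:SW}, the image of a good component is $\cC_\lam$. Thus $\pi_*[\cS(\lam)]=m_\lam\cC_\lam$.

Taking $\mu=\lam$ shows that $m_\lam$ is the multiplicity of $\cC_\lam$ in $\cX^\lam_\F$. Over a general $\rhobar\in\cC_\lam$, all points of $\cW(\lam)$ are good of type $\lam$. So all crystalline lifts of $\rhobar$ of Hodge type $\lam$ are ordinary. The roots take the diagonal of $\rhobar$ to characters different from $1$ and $\omega$. Hence the ordinary crystalline lifting ring is nonzero and formally smooth, and $m_\lam=1$.
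\end{proof}

\subsection{Semisimple points}
At a resonant index $j$, the output of step $j-1$ gives a morphism to the base $\cB'$ of \S\ref{sub:res}. Indeed, on $S^\circ(\mu_{j-1})$ the output connection preserves the Lagrangian $\Pi$ modulo $t^2$. So $\kappa$ vanishes on the line $e=\Pi\cap\ker(1-2A)$. If $j$ is simply resonant, the morphism extends to $S(\mu_{j-1})$, since $1/2$ remains a simple eigenvalue.

\begin{prop}\label{prop:suff}
If $\lam\uparrow\mu$ and $(w,\lam)$ is not exceptional for $\mu$, then every monomial Wach module with data $(w,\lam)$ lies on a generically good component of $\cS(\mu)$.
\end{prop}

\begin{proof}
The module $x$ lies in $\cS(\mu)$ by Lemma \ref{lem:fixed}. The eigenvalue of $A_{j-1}$ on $\ell_j$ is $-\theta(w_j\lam_{j-1})/2$. So by Lemma \ref{lem:res}(2), step $j$ lies in $S'$ at each simply resonant $j$.

Let $j$ be doubly resonant with $\lam_{j-1}\ne\mu_{j-1}$, so that $\al(\lam_{j-1})=0$. For $\xi\in\{\be,\theta\}$, replace $F_{j-1}$ by $t^{\lam_{j-1}}x_\xi(zt^{-p})n_{j-1}$. This satisfies \eqref{eq:W}, and it has type $\mu_{j-1}$ for $z\ne0$. The two choices of $\xi$ give the two coordinate lines of $\ker(1-2A_{j-1})$ as $e$. Choose $\xi$ so that the other line $e'$ is not $\ell_j$.

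If $\be(\mu_{j-1})=p-1$, the output is unchanged modulo $t^4$. If $\be(\mu_{j-1})=1$, we make a constant change of basis in $x_\xi(\F z)$, after which the output is changed by a factor in $x_\xi(zt^2\F[[t]])$. Here $E_\xi$ is the long root vector that is nonzero on $e'$. As $\ell_j\ne e'$, the root $w_j\xi$ is not $-\theta$. So the output of step $j$ changes only in degrees at least $2p-(p-1)$. We obtain a curve through $x$ in the chart of $\cS(\mu)$. These modifications at different $j$ do not interact.

It suffices to treat a general point of the resulting family. So we may assume that $\lam_{j-1}=\mu_{j-1}$ at each doubly resonant $j$. Step $j$ then lies in $S'$ by Lemma \ref{lem:res}(3).

Now form the intersection \eqref{eq:glue} near this point, using $S'$ and $\cB'$ at the resonant indices. Since $\cB'$ is smooth, each component has dimension at least $4f$, and it injects into $\cS(\mu)$. Apply Proposition \ref{prop:comp} to a component through our point. In case (a) the index $j$ is resonant, which contradicts Lemma \ref{lem:res}(1). In case (b) it is doubly resonant with $\lam_{j-1}\neq\mu_{j-1}$, which we have excluded. So the component is generically good.
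\end{proof}

Let $\rhobar$ be semisimple, and let $Z$ be the centralizer of $\rhobar(I_K)$. It is connected reductive. By Steinberg's theorem, Frobenius normalizes a Borel subgroup of $Z$ and a maximal torus in it. Conjugate so that this torus is $T$. We call such a choice \emph{adapted}. It gives bases of the \'etale $(\varphi,\Gamma)$-module of $\rhobar$ in which $\varphi$ is given by matrices $F^0_j\in N(T)(\F((t)))$, and $\gamma$ by elements of $T(1+t\F[[t]])$.

\begin{prop}\label{prop:nec}
If $\rhobar\in\cC_\mu$, then for any adapted choice there is a monomial Wach module for $\rhobar$, diagonal in these bases, whose data $(w,\lam)$ satisfy $\lam\uparrow\mu$ and are not exceptional.
\end{prop}

\begin{proof}
By Proposition \ref{prop:push}, $\rhobar$ has a Wach module $(M_j)$ on a generically good component of $\cS(\mu)$. Its step $j$ lies in $S(\mu_j)$, and in $S'$ if $j$ is simply resonant.

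View lattices as points of the building of $G(\F((t)))$. Measure distance by the value of $\theta$ on the relative position. The map $\Phi_j=F_j^0\varphi$ preserves the standard apartment and multiplies distances by $p$. So there are unique points $y_j$ of the apartment with $\Phi_j(y_{j-1})=y_j$. The roots that are integral at $y_0$ are those of $Z$. The adapted Borel subgroup therefore gives alcoves $\mathfrak c_j$, with $y_j$ in their closures, such that $\Phi_j(\mathfrak c_{j-1})\supset\mathfrak c_j$. Their pro-unipotent Iwahori subgroups satisfy $F_j^0\varphi(I_{j-1})(F^0_j)^{-1}\subset I_j$. So the retractions onto the apartment along $I_j$-orbits commute with the $\Phi_j$.

Let $M_j^0$ be the retraction of $M_j$. These lattices form a monomial Wach module. If $D$ is the largest distance from an $M_j$ to $y_j$, then $pD\le D+3(p-1)$, so $D\le3$.

Consider the first six terms of the logarithmic series of $\gamma$ acting on $M_j[1/t]$. On each coordinate line their sum agrees with $\log(\gamma)(t)/t$ times a diagonal logarithmic connection $\nba_j^0$, up to an operator raising valuations by $7$. Since $D\le3$, the error maps $M_j$ into $t^4M_j$. So $\nba^0_j$ preserves $M_j$ and induces $\nba_j$ on it.

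A rational interior point of $\mathfrak c_j$ defines a cocharacter of the product of $T$ and the loop rotation torus. It contracts $I_j$ to the identity, and contracts $\nba_j^0$ to its constant part. Taking limits shows that $M_j$ and $M^0_j$ have residues with the same eigenvalues, and that step $j$ of $(M_j^0)$ has type at most $\mu_j$. For singular $\mu_j$ this gives $\lam_j\uparrow\mu_j$, by \S\ref{sub:alcoves}.

For nonsingular $\mu_j$, Lemma \ref{lem:strata} shows that $M_j=\Phi_j(x)$ for a point $x$ in an open alcove. Membership in $S(\mu_j)$ or $S'$ is a closed condition on the triple consisting of $\nba^0_{j-1}$, $M_{j-1}$ and this alcove. It is invariant under $T$ and under loop rotation. The contraction attached to $\mathfrak c_{j-1}$ takes $M_{j-1}$ to $M^0_{j-1}$, and $x$ to $\Phi_j^{-1}(M_j^0)$. So step $j$ of $(M^0_j)$ satisfies the same condition. Lemma \ref{lem:res}(2) completes the proof.
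\end{proof}

\section{Global setup}\label{sec:global}

\subsection{Hypotheses}\label{sub:hyp}
Let $\cG/F$ be the inner form of $\GSp_4$ that is split at all finite places and compact modulo center at infinity. Define $W(\rbar)$ using algebraic automorphic forms on $\cG$, as in \cite[\S5.3]{Lee}. We assume that
\begin{itemize}
\item $\rbar$ is odd, vast and tidy, and $\rbar|_{G_{F(\zeta_p)}}$ is absolutely irreducible;
\item $\rbar$ has a lift that comes from a regular algebraic cuspidal automorphic representation and is potentially crystalline above $p$.
\end{itemize}

Let $\mu=(\mu_v)_{v|p}$ be paritious, with central character matching $\simc(\rbar)$. Choose a lift $\psi$ of $\simc(\rbar)$ that is a power of the cyclotomic character, of the same parity as $\mu$, times a character of order prime to $p$. At each $v|p$ there is a potentially crystalline character with trivial reduction, twisting by which makes Hodge type $\mu_v$ compatible with $\psi$. The twist changes neither the reduction of $V(\mu_v)$ nor the special fiber of the lifting ring, and we suppress it.

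Fix a sufficiently small level $U$. The construction of \cite[\S5.4]{Lee} gives an exact functor $M_\infty$ with the following properties. We have $M_\infty(\sig)\ne0$ if and only if $\sig$ is modular at level $U$. The modules $M_\infty(V(\mu))$ and $M_\infty(\sig(\mu))$ are zero or maximal Cohen--Macaulay over $R^p\ctimes R^\mu$ and its special fiber, respectively. Here $R^\mu$ is the completed tensor product of the crystalline lifting rings above $p$ with similitude $\psi$. The ring $R^p$ is a power series ring over the completed tensor product of the lifting rings at the other ramified places.

\subsection{Cycles of patched modules}

\begin{prop}\label{prop:patch}
There is an effective cycle $Z^p$ on $R^p/\varpi$, depending on $U$ and $\psi$ but not on $\mu$, such that
\[
Z(M_\infty(V(\mu))/\varpi)=Z^p\times Z(R^\mu/\varpi).
\]
If some $R^\mu$ is nonzero, then $Z^p\ne0$ for suitable $U$.
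\end{prop}

\begin{proof}
Choose components $\cC$ of $R^p$ and $\mathcal D$ of $R^\mu$. By Theorem \ref{thm:PD}, the points of $\mathcal D$ are potentially diagonalizable, and so is the given automorphic lift above $p$. By \cite[Theorem 3.4]{PT}, $\rbar$ has a lift $r$ with similitude $\psi$ lying on the chosen local components. By \cite[Theorem 4.2.1]{BLGGT} and descent to $\cG$, as in \cite[Lemma 4.4.4]{EL}, $r$ is automorphic. Its local parameters are pure, so it defines a regular point of $(R^p\ctimes R^\mu)[1/p]$ \cite{BG}.

The generic rank of $M_\infty(V(\mu))$ on $\cC\times\mathcal D$ is therefore the dimension of the eigenspace of $r$. By multiplicity one in packets of general type \cite[\S11]{RW}, this dimension is
\[
\prod_{v\nmid p}\ \sum_{\pi_v}\dim\pi_v^{U_v},
\]
where $\pi_v$ runs over the $L$-packet of $r|_{G_{F_v}}$.

This number depends only on $\cC$. Indeed, two pure parameters on the same local component have conjugate restrictions to $I_{F_v}\times\mathrm{SL}_2$. Their Frobenius elements lie in the same coset of the identity component of the centralizer. The semisimple elements of such a coset are conjugate into a single coset of a torus. So both parameters are unramified twists of one discrete parameter of a Levi subgroup. As they are essentially tempered, the sum of each packet is the corresponding parabolic induction \cite{GT}. The dimension of its $U_v$-invariants does not depend on the twist.

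Denote the rank by $m(\cC)$, and take $Z^p=\sum m(\cC)[\cC/\varpi]$. For the last assertion, choose $U$ so that one such $r$ contributes at level $U$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{The Breuil--M\'ezard conjecture}

\begin{thm}\label{thm:BM}
For every $\mu\in X_\reg^\cJ$ we have $Z(\cX^\mu_\F)=\sum_\sig[\overline{V(\mu)}:\sig]\cZ_\sig$. No other collection of cycles satisfies these identities.
\end{thm}

\begin{proof}
By Proposition \ref{prop:push} and \S\ref{sub:SW}, the coefficients of the $\cC_\lam$ on both sides are products over $j$. For singular $\mu_j$ there is only one term on each side. For nonsingular $\mu_j$, the factors of the cycles $\cZ$ in levels $0,1,2,3$ are $[S_0]$, $[S_1]$, $[S_2]+[S_0]$, $[S_3]$. The sums of consecutive terms are the cycles of Proposition \ref{prop:cycle}. Uniqueness holds because the system is unitriangular.
\end{proof}

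\begin{thm}\label{thm:tame}
The three conditions of Theorem \ref{thmx:tame} are equivalent.
\end{thm}

\begin{proof}
Clearly (2) implies (1). Suppose that $\rhobar\in\cC_{\mu'}$ for a term of $\cZ_{\sig(\mu)}$. Proposition \ref{prop:nec} gives a pair $(w,\lam)$ with $\lam\uparrow\mu'\uparrow\mu$ that is not exceptional for $\mu'$. Neither $\be$ nor $\theta$ is $1$ modulo $p$ on a nonsingular element of $X_\reg$ of level $2$. So at each simply resonant index $j$ of $\mu$ we have $\mu'_j=\mu_j$ and $\mu'_{j-1}=\mu_{j-1}$. Hence the pair is not exceptional for $\mu$, and (1) implies (3).

Assume (3). By Propositions \ref{prop:suff} and \ref{prop:push}, some semisimple $\rhobar_0$ with the same inertial type as $\rhobar$ lies on $\cC_\mu$. Apply Proposition \ref{prop:nec} to $\rhobar_0$. After conjugation, the same Borel subgroup and torus of $Z$ are adapted to both $\rhobar$ and $\rhobar_0$. Their Frobenius elements then differ by an element of $T(\F)$. So $\rhobar$ also has a monomial Wach module with nonexceptional data, and Proposition \ref{prop:suff} gives (2).
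\end{proof}

\subsection{The weight part of Serre's conjecture}

\begin{thm}\label{thm:SWC}
Under the hypotheses of \S\ref{sub:hyp}, a regular paritious weight $\sig=\otimes_{v|p}\sig_v$ lies in $W(\rbar)$ if and only if $\rbar|_{G_{F_v}}\in\cZ_{\sig_v}$ for all $v|p$.
\end{thm}

\begin{proof}
Both conditions force the central character of $\sig$ to match $\simc(\rbar)$. Linked cocharacters have the same similitude, so one choice of $\psi$ and of twists serves for all weights below $\sig$. Combine Proposition \ref{prop:patch} with the pullback of Theorem \ref{thm:BM} to the lifting rings. By exactness and unitriangularity, $Z(M_\infty(\sig))$ is the product of $Z^p$ and the pullbacks of the $\cZ_{\sig_v}$. Since $M_\infty(\sig)$ is zero or maximal Cohen--Macaulay, it is nonzero exactly when this cycle is nonzero.
\end{proof}

\subsection{Crystalline lifts do not detect Serre weights}

\begin{cor}\label{cor:counter}
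Let $K=\Q_p$ and $p\ge29$. Choose $\mu$ with $(\al,\be)(\mu)=(p-4,9)$. Put $\lam=\mu^{(0)}$, so that $(\theta,\be)(\lam)=(9,1)$, and choose $w$ with $\theta(w\lam)=-1$. Every semisimple $\rhobar$ of inertial type $\tau(w,\lam)$ has a crystalline lift of Hodge type $\mu$, but does not lie on $\cZ_{\sig(\mu)}$.
\end{cor}

\begin{proof}
We have $\theta(\mu)=2p+1$, so $\mu$ has level $3$ and the unique index is simply resonant. By Theorem \ref{thm:tame}, $\rhobar\in\cC_\lam$. By Proposition \ref{prop:push}, $\cC_\lam\subset\cX^\mu_\F$. This gives the lift.

No root is trivial on $\tau(w,\lam)$, so the torus $T$ is adapted. By Proposition \ref{prop:nec} and Theorem \ref{thm:tame}, it suffices to consider a monomial lattice $M$ with data $(w,\lam)$ and show that every lattice $t^\nu M$ of type $\lam'\uparrow\mu$ is exceptional. Both lattices lie within distance $3$ of $y_0$, so all root values of $\nu$ have absolute value at most $6$.

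Use coordinates given by the two long roots, the first being attached to the Hodge line of $M$. The residue of $M$ is $(1,\pm9)$. That of $t^\nu M$ is obtained by adding $\nu$, and it must be a signed permutation of $(1,9)$ modulo $p$. As $p\ge29$, this forces $\nu=(0,0)$ or $\nu=(-2,0)$. The first lattice is exceptional by construction. The second has Frobenius matrix $t^{-\nu}t^\lam n\,t^{p\nu}$, which has type $\mu^{(1)}$. Its Hodge line is the coordinate line dual to that of $M$, and the new residue acts on it by $1/2$. So it is exceptional as well.
\end{proof}

By the uniqueness in Theorem \ref{thm:BM}, $\sig(\mu)$ is not a Serre weight of this $\rhobar$ for any system of Breuil--M\'ezard cycles. By Theorem \ref{thm:SWC}, it is not the local component of a regular paritious modular weight of any globalization satisfying \S\ref{sub:hyp}. Thus the first equality in \eqref{eq:BGK} fails for $\GSp_4$.

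\appendix
\section{Potential diagonalizability}\label{app}

\begin{thmapp}\label{thm:PD}
Let $L/\Q_p$ be finite. Every potentially crystalline $\rho:G_L\to\GL_n(\overline\Q_p)$ with regular Hodge--Tate weights is potentially diagonalizable.
\end{thmapp}

Potential diagonalizability does not depend on the lattice, and is unaffected by finite restriction and by semisimplification \cite[\S1.4]{BLGGT}. By induction on $n$ we may assume that $n\ge2$ and that $\rho$ is irreducible on every open subgroup. We may also assume that $\rho$ is crystalline of effective Hodge type $(\mu_\sig)$, that $\rhobar$ is trivial, and that the residue degree of $L$ is at least $2$.

By the Hodge--Newton decomposition, the Newton polygon of $\rho$ meets its Hodge polygon only at the endpoints. After enlarging $L$, choose a sum $\rho'$ of crystalline characters with the same Hodge type, trivial reduction, and the same property. For this it suffices to assign the weights to the characters in increasing order at one embedding and in decreasing order at another. We first connect $\rho$ and $\rho'$ through Breuil--Kisin modules, and then approximate the connecting family by a crystalline one.

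The reductions of the two Breuil--Kisin modules are points of the Kisin variety of the trivial representation. This projective variety classifies cycles of lattices $\Lambda_j\subset\F((u))^n$ such that $\varphi(\Lambda_{j-1})$ has position at most $\sum_{\sig|j}\mu_\sig$ relative to $\Lambda_j$.

\begin{lemapp}\label{lem:conn}
After adjoining a sufficiently high $p$-power root of a uniformizer to $L$, the two points lie on the same connected component of the Kisin variety.
\end{lemapp}

\begin{proof}
The extension replaces $u$ by $v=u^{1/N}$. The defining conditions are lower bounds on the valuations of $\wedge^i\varphi$ at each $j$, for $0<i<n$. Call $(i,j)$ \emph{tight} if equality holds. Regularity implies that a tight pair has a leading term of rank one. The tight pairs thus define two parabolic subgroups of $\GL(\Lambda_j/u)$, one from the incoming and one from the outgoing Frobenius map.

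The reduction of the normalized trace of the iterated Frobenius on $\wedge^i$ is a regular function on the Kisin variety. It vanishes at our two points by the condition on Newton polygons, and hence on their connected components. So if a point of these components has a tight pair, the two parabolic subgroups are not opposite for some $j$. Choose a common maximal torus. There is a root $\xi$ that lies in both parabolic subgroups and in the unipotent radical of one of them.

Replace $\Lambda_j$ by $x_\xi(z/v)\Lambda_j$, for $z\in\PP^1$. For finite $z$ the leading terms at tight pairs are unchanged. At $z=\infty$ none of their valuations decreases, and one increases. For large $N$ the other terms are negligible and the strict inequalities remain strict. So this curve lies in the Kisin variety and ends at a point with fewer tight pairs. By induction we may assume that neither of our points has a tight pair.

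For each $j$ join the two lattices by a geodesic in the building. Along these geodesics the valuation of $\wedge^i\varphi$ is a minimum of affine functions. So the inequalities hold with a uniform margin, which after base change is proportional to $N$. The determinants of the two lattices agree. We can therefore follow the geodesics at bounded distance by a chain of lattices, changing one $\Lambda_j$ by a coroot at each step. Consecutive terms are joined by a $\PP^1$ that stays at bounded distance. For large $N$ these curves lie in the Kisin variety.
\end{proof}

The framed deformations of finite height of the trivial representation of $G_{L_\infty}$ are represented by a Noetherian ring \cite{Kim}. Its Kisin resolution with Hodge type at most $\mu$ is smoothly equivalent to the local model of $\mathrm{Res}_{L/\Q_p}\GL_n$. That model is flat and normal, and its special fiber is the reduced Schubert variety \cite{Lev}. By the argument of \cite[Corollary 2.4.10]{Kis09}, the connected components of the generic fiber correspond to those of the Kisin variety. By normality, the open locus of Hodge type exactly $\mu$ in such a component is connected. So $\rho$ and $\rho'$ lie on a connected reduced rigid space $\mathfrak X$ carrying Breuil--Kisin modules of constant Hodge type.

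Let $\BB=B_{\max}^+$, and let $\bt$ be Fontaine's period. A \emph{period datum} over a reduced $E$-affinoid algebra $R$ consists of
\[
b\in\GL_n(L_0\otimes R),\qquad M\in M_n(\BB\ctimes R),\qquad Y\in\GL_n(B_\dR^+\ctimes R).
\]
We require that $b\varphi(M)=M$, that $\bt^hM^{-1}$ is integral, and that $M$ and $Y\bt^\nu$ span the same $B_\dR^+\ctimes R$-lattice. Here $h$ and the cocharacters $\nu=(\nu_\sig)$ are fixed.

Locally on $\mathfrak X$, the Breuil--Kisin module gives a period datum by \cite[\S\S2.4--2.5]{Kis08}. Explicitly, let $F$ be its Frobenius matrix. Let $\Xi\equiv1$ solve $F\varphi(\Xi)=\Xi F(0)$ on the open disc, and let $Y_0$ solve $F\varphi(Y_0)=Y_0$ and express a basis of the $G_{L_\infty}$-representation. Up to a Tate twist, take $b=\varphi(F(0))$ and
\[
M=\varphi(\Xi)^{-1}\varphi(Y_0)=\varphi(\Xi)^{-1}F^{-1}Y_0 .
\]
The matrices $\varphi(\Xi)$ and $Y_0$ are invertible over $B_\dR^+\ctimes R$. So $Y$ is obtained from the Cartan decomposition of $F$, which exists locally as the type is constant. At a crystalline point the lattice is the one given by the Hodge filtration.

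\begin{lemapp}\label{lem:approx}
Let $(b,M,Y)$ be a period datum. If $L'/L$ is finite and $Y'\in\GL_n(L'\otimes R)$ is sufficiently close to $Y$ modulo $\bt^h$, then $(b,Y'\bt^\nu)$ comes from a continuous representation $G_{L'}\to\GL_n(R)$ that is crystalline at every point. The required closeness does not depend on $L'$.
\end{lemapp}

\begin{proof}
Put $g=Y'Y^{-1}$. Let $\cN$ be the kernel of $M$ on the Banach module $(\bt^{-h}B_\dR^+/B^+_\dR)\ctimes R^n$. By the fundamental exact sequence, the map $\bt^{-h}\BB^{\varphi=p^h}\to\bt^{-h}B^+_\dR/B^+_\dR$ has a continuous linear section $s$. For each standard basis vector $e$, consider the equation
\[
z+M^{-1}(g^{-1}-1)M(e+s(z))=0\qquad\text{in }\cN .
\]
Its linear part is close to the identity, so it has a unique small solution. Let $Z$ be the matrix with columns $s(z)$, and put $M'=M(1+Z)$. Then $b\varphi(M')=M'$, and the columns of $M'$ lie in the lattice spanned by $Y'\bt^\nu$.

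At every point, $\det(1+Z)$ is $\varphi$-invariant and has coefficients in $B_\dR^+$. It is therefore a scalar, and it is close to $1$. So $M'$ spans this lattice. Its columns form a basis of $V_{\mathrm{cris}}$ of the filtered module defined by $b$ and $Y'$, which is thus admissible. For $\sig\in G_{L'}$, the matrix $M'^{-1}\sig(M')$ has scalar entries at every point. As $R$ is reduced, it lies in $\GL_n(R)$, and it is continuous in $\sig$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PD}]
Approximations $Y'$ exist because $\overline\Q_p$ is dense in $B_\dR^+/\bt^h$ \cite{Col}. If $R$ is connected, then either all members of the family in Lemma \ref{lem:approx} are potentially diagonalizable or none is. Indeed, after enlarging $L'$ the family is residually trivial. It then maps to the smooth generic fiber of a crystalline lifting ring, and so to a single irreducible component.

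Consider a period datum over a finite extension of $E$. Any two sufficiently close approximations $Y',Y''$ are joined by the approximation $Y'+X(Y''-Y')$ over the closed unit disc. So either all sufficiently close approximations are potentially diagonalizable or none is. By Lemma \ref{lem:approx}, this alternative is constant in any period datum over a connected affinoid.

The alternative does not depend on $Y$. Two choices differ by a unit of the ring of integral matrices preserving the lattice $\bt^\nu$. The line joining them consists of valid choices away from the zeros of a determinant, and we can remove small discs around these zeros. So the alternative is a well-defined function on $\mathfrak X$ that is constant on the members of an admissible covering. It is therefore constant.

At $\rho$ and $\rho'$ we can take $Y$ defined over $L$ and $Y'=Y$. This recovers the representations themselves, up to a fixed twist and duality. Since $\rho'$ is diagonal, $\rho$ is potentially diagonalizable.
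\end{proof}

\end{document}
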